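\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Soliton clusters for NLS in 2d and 3d]{Soliton clusters for the supercritical nonlinear Schr\"odinger equation in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
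We study solutions of the focusing $L^2$-supercritical Schr\"odinger equation in two and three dimensions which converge to a sum of $N$ ground states with a common velocity and frequency. In the known examples the solitons separate like $2\log t$. For $N=2$ we classify all such solutions, with no assumption on symmetry, phases or rate of convergence. We prove that the law $2\log t$ also holds for $N=3$, and for every $N$ unless the solitons approach a balanced configuration. Finally, we show that the law is false in general: there is a solution with seven solitons which separate like $\frac{2}{\sqrt3}\log t$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper deals with the focusing equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,
\end{equation}
where, throughout,
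\[
d=2 \text{ and } p>3,\qquad\text{or}\qquad d=3\text{ and }3\le p<5 .
\]
These powers are $L^2$-supercritical and energy-subcritical, and they include the 3d cubic equation. The equation is locally well-posed in $H^1$ (see \cite{Caz}), and it conserves the action
\[
S(u):=\frac12\|\nabla u\|_{L^2}^2+\frac12\|u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$. It generates the soliton $e^{it}Q$.

Multi-solitons with distinct velocities were constructed in \cite{MM,CMM}. Their solitons interact only through exponentially small terms. We are interested in the opposite case, in which all solitons have the same limiting velocity and frequency, so that the interaction drives the motion. By the Galilean and scaling invariances, we may take the velocity to be $0$ and the frequency to be $1$. Let $N\ge2$. We call a solution $u\in C([T_0,\infty);H^1)$ an \emph{$N$-cluster} if there are continuous functions $x_k(t)\in\R^d$, $\gamma_k(t)\in\R$ such that
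\begin{equation}\label{cluster}
\Big\|u(t)-e^{it}\sum_{k=1}^Ne^{i\gamma_k(t)}Q(\cdot-x_k(t))\Big\|_{H^1}\to0,\qquad
r_{\min}(t):=\min_{j\ne k}|x_j(t)-x_k(t)|\to\infty
\end{equation}
as $t\to\infty$. We set
\[
\Lambda(t):=2\log t-\tfrac{d-1}{2}\log\log t .
\]
Following the work of Martel and Rapha\"el \cite{MR} on the $L^2$-critical equation, Nguy\~{\^e}n proved that clusters exist.

\begin{theorem*}[\cite{Ngu}]
There is an even $2$-cluster with $\gamma_1=\gamma_2$ and $|x_1(t)-x_2(t)|=\Lambda(t)+\mathrm{const}+o(1)$.
\end{theorem*}

He also observed that his method applies to regular polygons. See \cite{MN,GI2} for related constructions in one dimension.

It is natural to ask whether these are the only $2$-clusters, and whether every cluster obeys the \emph{logarithmic law} $r_{\min}=\Lambda+O(1)$. Such converse statements are known for some real-valued equations on the line.

\begin{theorem*}[\cite{Jen}]
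For the $L^2$-supercritical generalized KdV equation, every pure two-soliton with both speeds equal to $1$ consists of solitons of the same sign, at distance $2\log t+\mathrm{const}+o(1)$.
\end{theorem*}

Jendrej conjectured in \cite{Jen} that those solutions form a finite-dimensional manifold. For kinks of scalar fields on the line, the logarithmic law and the manifold structure were established by Jendrej, Kowalczyk and Lawrie \cite{JKL} for two kinks, and by Jendrej and Lawrie \cite{JL} for any number. In higher dimensions, two-solitons have been classified for the damped Klein--Gordon equation \cite{CMYZ}, where the dissipation is essential.

For \eqref{NLS} there are two new difficulties. The force between two solitons depends on their relative phase (see \cite{HL}), which is itself a dynamical variable. Moreover, when $d\ge2$ the solitons can rotate around each other, and the forces acting on a soliton can cancel. To our knowledge both questions have remained open in this setting, even for $N=2$. We answer the first one completely, and we show that the answer to the second depends on $N$.

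\subsection{Main results}

Let $e_1$ be the first coordinate vector. We put
\[
m:=\frac12\|Q\|_{L^2}^2,\qquad I(r):=\int_{\R^d} Q(x)^pQ(x-re_1)\,dx,
\]
and we define $r_*(t)$ by $\int_0^{r_*(t)}(m/8I(r))^{1/2}dr=t$. We will see that $r_*=\Lambda+\mathrm{const}+o(1)$.

\begin{theorem}[Classification of $2$-clusters]\label{thm1}
\leavevmode
\begin{enumerate}
\item For every $2$-cluster $u$ there are $x_\infty\in\R^d$, $\gamma_\infty\in\R$ and a unit vector $e$ such that
\[
\Big\|u(t)-e^{i(t+\gamma_\infty)}\sum_\pm Q\Big(\cdot-x_\infty\pm\frac{r_*(t)}2e\Big)\Big\|_{H^1}\lesssim t^{-9/10}.
\]
Moreover, $u(t)$ is invariant under all isometries which fix the line $x_\infty+\R e$ pointwise.
\item Call $u$ \emph{normalized} if $x_\infty=0$, $\gamma_\infty=0$, $e=e_1$. For every large $T$ there are an open box $\mathcal O_T\subset\R^3$ and a bi-Lipschitz embedding $\Phi_T:\mathcal O_T\to H^1$ with the following properties. Every solution with $u(T)\in\Phi_T(\mathcal O_T)$ is a normalized $2$-cluster. Conversely, every normalized $2$-cluster satisfies $u(T)\in\Phi_T(\mathcal O_T)$ for all sufficiently large $T$.
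\end{enumerate}
\end{theorem}

\begin{remark}
Thus the $2$-clusters depend on exactly $2d+3$ parameters. The three coordinates on $\mathcal O_T$ correspond to time translation and to the stable direction of each soliton. This is the analogue for \eqref{NLS} of the conjecture in \cite{Jen}.
\end{remark}

Consider finitely many points $\xi_k\in\R^d$ with $|\xi_j-\xi_k|\ge1$ for $j\neq k$, and phases $\theta_k$. We say that they form a \emph{balanced configuration} if there are weights $c_{jk}=c_{kj}\ge0$, not all zero, with $c_{jk}=0$ unless $|\xi_j-\xi_k|=1$, such that for every $j$
\begin{equation}\label{bal}
\sum_kc_{jk}\cos(\theta_k-\theta_j)\,(\xi_k-\xi_j)=0,\qquad\sum_kc_{jk}\sin(\theta_k-\theta_j)=0 .
\end{equation}

\begin{theorem}[The logarithmic law]\label{thm2}
Let $u$ be an $N$-cluster. Then $r_{\min}(t)\le\Lambda(t)+C$ for large $t$, and at least one of the following holds.
\begin{enumerate}
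\item $r_{\min}(t)=\Lambda(t)+O(1)$.
\item There are $t_n\to\infty$ and a group of the solitons whose relative positions divided by $r_{\min}(t_n)$, and whose phases modulo $2\pi$, converge along $t_n$ to a balanced configuration.
\end{enumerate}
Case (2) is impossible if $N\le3$. It is also impossible, for any $N$, if $\liminf_{t\to\infty}\cos(\gamma_j-\gamma_k)>0$ for all $j,k$.
\end{theorem}

Let $n_1,\dots,n_6$ be the vertices of a regular hexagon inscribed in a unit circle centered at $0$. Together with the center, taken with the opposite sign, they form a balanced configuration. This configuration does break the law.

\begin{theorem}[Failure of the law]\label{thm3}
There is a $7$-cluster $u$ such that
\[
\Big\|u(t)-e^{it}\Big(\sum_{k=1}^6Q(\cdot-\bar r(t)n_k)-Q\Big)\Big\|_{H^1}\lesssim t^{-1/10},\qquad
\bar r(t)=\frac{\Lambda(t)}{\sqrt3}+\mathrm{const}+o(1).
\]
\end{theorem}

\begin{remark}
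Balanced configurations of bumps are familiar from the construction of sign-changing stationary solutions; see \cite{AMPW}. For the damped Klein--Gordon equation in the plane, Ishizuka \cite{Ish} showed that there is no multi-soliton with one soliton of one sign and six of the other.
\end{remark}

\begin{remark}
We do not decide whether the law holds for $4\le N\le6$. Supercriticality is used in an essential way. The conditions $d\le3$ and $p\ge3$ serve only to make the nonlinearity regular enough.
\end{remark}

\subsection{Idea of proof}

Our starting point is the key lemma of Gustafson and Inui \cite[Lemma 4.6]{GI}. They study odd threshold solutions on the line, and they observe that two solitons of opposite signs have action larger than $2S(Q)$, by an amount comparable to their interaction. Since the action of their solution is exactly $2S(Q)$, this sign controls the position of the solitons.

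An $N$-cluster is also a threshold solution, in the sense that $S(u)=NS(Q)$. We carry out the same expansion with free phases, velocities and frequencies, and we obtain
\begin{equation}\label{idea}
K+c\|\eps\|_{H^1}^2\le U+o(W).
\end{equation}
Here $\eps$ is the remainder, $K$ is the kinetic energy of the modulation parameters, $U=\sum_{j<k} I(|x_j-x_k|)\cos(\gamma_j-\gamma_k)$, and $W$ is the same sum without the cosines. The frequencies enter $K$ with a positive sign precisely because the equation is supercritical. So the interaction cannot be repulsive on the whole, and it controls all other quantities. Combining \eqref{idea} with two monotonicity formulas, we get $W\approx t^{-2}$ away from balanced configurations. For the hexagon, the contributions of the nearest neighbors to $U$ cancel exactly. The second neighbors, at distance $\sqrt3\,r_{\min}$, attract each other, and they set the rate.

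Several other tools are borrowed. The correction of the momenta by terms quadratic in $\eps$ comes from \cite{Jen}, after \cite{RS}. Energy functionals with localized mass and momentum go back to \cite{MMT,MM}. The reduction of a classification problem to an ODE by the Lyapunov--Schmidt method follows \cite{JKL,JL}.

\subsection{Notation}

We write $\la g,h\ra:=\operatorname{Re}\int g\bar h\,dx$ and $\|g\|:=\|g\|_{H^1}$. A dot denotes $d/dt$, and $a\approx b$ means $a\lesssim b\lesssim a$. We identify $\mathbb C$ with $\R^2$ and put $f(z):=|z|^{p-1}z$, $F(z):=|z|^{p+1}/(p+1)$. Since $p\ge3$, the real derivative $D^2f$ is locally Lipschitz. We set $Q_\omega(x):=\omega^{1/(p-1)}Q(\sqrt\omega x)$ and
\[
\kappa:=-\frac12\frac{d}{d\omega}\Big|_{\omega=1}\|Q_\omega\|_{L^2}^2=\Big(\frac d2-\frac2{p-1}\Big)m>0 .
\]
On unit time intervals we use the norms
\[
\|g\|_{(t)}:=\|g\|_{L^\infty([t,t+1];H^1)}+\|g\|_{L^{p-1}([t,t+1];L^\infty)},\qquad
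\|h\|_{(t)'}:=\|h\|_{L^1([t,t+1];H^1)}.
\]
For functions on $[T,\infty)$ we put $[g]_s:=\sup_{t\ge T}t^s\|g\|_{(t)}$. Finally, $\nu:=1/100$.

\section{Preliminaries}

\subsection{Sums of solitons}

\begin{lemma}\label{lemI}
There is $A>0$ such that, for $0\le j\le3$ and $r\to\infty$,
\[
I^{(j)}(r)=(-1)^jA\,r^{-\frac{d-1}2}e^{-r}(1+O(r^{-1})).
\]
\end{lemma}

\begin{proof}
Both $Q$ and $-Q'$ equal $c_Qr^{-(d-1)/2}e^{-r}(1+O(r^{-1}))$ for some $c_Q>0$; see \cite[Section 1.2]{Ngu}. By the radial equation, the same holds for $Q''$ and $-Q'''$. In $I^{(j)}(r)=\int Q(x)^p(\partial_1^jQ)(re_1-x)dx$, the region $|x|>r/2$ contributes $O(e^{-3r/2})$. For $|x|\le r/2$ we have
\[
(\partial_1^jQ)(re_1-x)=(-1)^jc_Qr^{-\frac{d-1}2}e^{-r}\big(e^{x\cdot e_1}+O(r^{-1}(1+|x|^2)e^{|x|})\big).
\]
The claim follows with $A=c_Q\int Q^pe^{x\cdot e_1}dx$.
\end{proof}

In particular $I(\Lambda(t))\approx t^{-2}$. Integrating the definition of $r_*$, we also get
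\begin{equation}\label{rstar}
I(r_*(t))=\frac m{2t^2}\Big(1+O\Big(\frac1{\log t}\Big)\Big),\qquad r_*=\Lambda+\mathrm{const}+o(1).
\end{equation}

Our parameters are $\sigma=(q,b)$, where $q=(x_k,\gamma_k)_{k\le N}$ and $b=(v_k,\lambda_k)_{k\le N}$ belong to $(\R^d\times\R)^N$. We define
\[
\Psi_k:=e^{i\gamma_k+iv_k\cdot(x-x_k)}Q_{1+\lambda_k}(x-x_k),\qquad\Psi:=\sum_k\Psi_k,\qquad Z_\alpha:=\partial_\alpha\Psi,
\]
where $\alpha$ runs over the coordinates of $\sigma$. We also set
\begin{gather*}
V:=Df(\Psi),\qquad L:=S''(\Psi)=-\Delta+1-V,\qquad G:=f(\Psi)-\sum_kf(\Psi_k),\\
\cN=\cN(\sigma,\eps):=f(\Psi+\eps)-f(\Psi)-V\eps,\\
\hat b:=(2v_k,\lambda_k)_k,\qquad\sM b:=(mv_k,\kappa\lambda_k)_k,\qquad K(b):=\sum_k\Big(m|v_k|^2+\frac\kappa2\lambda_k^2\Big),\\
U:=\sum_{j<k}I(|x_j-x_k|)\cos(\gamma_j-\gamma_k),\qquad W:=\sum_{j<k}I(|x_j-x_k|),
\end{gather*}
and $W_\nu:=W^{1-\nu}$, $R:=\log(1/W)$. We always assume that $W+|b|$ is small. By Lemma \ref{lemI}, the derivatives of $U$ and $W$ of order at most three are $O(W)$, and $\min_{j\ne k}|x_j-x_k|=R+O(\log R)$. The function $\Psi_k$ and its derivatives in $(x,\sigma)$, up to any fixed order, are $O(\zeta_k)$, where $\zeta_k:=e^{-(1-\nu/4)|x-x_k|}$. We have
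\begin{equation}\label{zeta}
\|\zeta_j\zeta_k\|_{L^1\cap L^\infty}\lesssim W_\nu\qquad(j\ne k).
\end{equation}

Let $\Xi(\sigma)$ be the vector with $x_k$-component $2v_k$, $\gamma_k$-component $\lambda_k+|v_k|^2$, and zero $b$-components. The equation for $Q_\omega$ gives the first identity below, and differentiating it gives the second:
\begin{equation}\label{ident}
S'(\Psi)=i\sum_\beta\Xi_\beta Z_\beta-G,\qquad
LZ_\alpha=i\sum_\beta\big(\Xi_\beta\,\partial_\beta Z_\alpha+(\partial_\alpha\Xi_\beta)Z_\beta\big)-\partial_\alpha G .
\end{equation}

Put $\Omega_{\alpha\beta}:=\la iZ_\alpha,Z_\beta\ra$. At $b=0$, up to translation and phase, the functions $Z_\alpha$ of one soliton are $-\nabla Q$, $iQ$, $ixQ$ and $\partial_\omega Q_\omega|_{\omega=1}$. Hence, in the variables $(q,b)$,
\begin{equation}\label{Omega}
\Omega=\begin{pmatrix}0&\sM\\-\sM&0\end{pmatrix}+O(|b|+W_\nu).
\end{equation}
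The derivatives of $\Omega$ are bounded, and $\partial_q\Omega=O(W_\nu)$. Therefore $H^1=\cZ_\sigma\oplus\cH_\sigma$, where
\[
\cZ_\sigma:=\operatorname{span}_\R\{Z_\alpha\},\qquad\cH_\sigma:=\{g\in H^1:\la iZ_\alpha,g\ra=0\text{ for all }\alpha\}.
\]
The projection $\Pi$ onto $\cH_\sigma$ and its derivative in $\sigma$ are uniformly bounded on $H^1$.

\subsection{Expansion of the action}

Part (2) of the next lemma is our version of \cite[Lemma 4.6]{GI}.

\begin{lemma}\label{key}
\leavevmode
\begin{enumerate}
\item $\|G\|+\|\partial_\sigma G\|+\|\partial_\sigma^2G\|_{L^2}\lesssim W_\nu$.
\item $S(\Psi)=NS(Q)+K-U+O(|b|^3+|b|W_\nu+W_\nu^2)$.
\item At $b=0$, the function $\mathsf e(q):=\la\nabla_q\Psi,G\ra-\nabla U$ satisfies $|\mathsf e|\lesssim W_\nu^2$ and $|\nabla \mathsf e|\lesssim W_\nu^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $f(0)=0$ and $f\in C^2$, we have $|G|\lesssim\sum_{j\ne k}\zeta_j\zeta_k$. A derivative of $G$ of order one or two is a sum of terms of two types. Either the term contains derivatives of two different solitons, or it is $D^lf(\Psi)-D^lf(\Psi_k)$, $l\in\{1,2\}$, applied to derivatives of $\Psi_k$. Both types obey the same bound, and we use \eqref{zeta}.

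(2) Since $\frac d{d\omega}S(Q_\omega)=\frac{1-\omega}2\frac d{d\omega}\|Q_\omega\|_{L^2}^2$, we have $\sum_kS(\Psi_k)=NS(Q)+K+O(|b|^3)$. If $\alpha$ is a parameter of the $k$-th soliton, then
\[
\partial_\alpha\Big(S(\Psi)-\sum_jS(\Psi_j)\Big)=\Big\la\sum_{j\ne k}S'(\Psi_j)-G,Z_\alpha\Big\ra=O(W_\nu).
\]
So we may assume $b=0$. In this case
\begin{equation}\label{pair}
\la\nabla\Psi_j,\nabla\Psi_k\ra+\la\Psi_j,\Psi_k\ra=\la f(\Psi_j),\Psi_k\ra=I(|x_j-x_k|)\cos(\gamma_j-\gamma_k).
\end{equation}
For bounded $z_1,\dots,z_N\in\mathbb C$, put $\Sigma:=\sum_{j\ne l}|z_j|^2|z_l|^2$. Taylor expansion around the $z_j$ of largest modulus, together with $p\ge3$, gives
\begin{gather}
\Big|F\Big(\sum_j z_j\Big)-\sum_jF(z_j)-\sum_{j\ne l}f(z_j)\cdot z_l\Big|\lesssim\Sigma,\label{pt1}\\
|z_k|\,\Big|f\Big(\sum_j z_j\Big)-\sum_jf(z_j)-Df(z_k)\sum_{j\ne k}z_j\Big|\lesssim\Sigma\qquad\text{for each }k.\label{pt2}
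\end{gather}
For $z_j=\Psi_j(x)$ we have $\int\Sigma\,dx\lesssim W_\nu^2$. Thus \eqref{pair} and \eqref{pt1} give $S(\Psi)-NS(Q)=U-2U+O(W_\nu^2)$.

(3) Let $\alpha$ be a coordinate of $(x_k,\gamma_k)$. Then $|Z_\alpha|\lesssim|\Psi_k|$, and $\la Z_\alpha,Df(\Psi_k)\Psi_j\ra=\partial_\alpha\la f(\Psi_k),\Psi_j\ra$ for $j\ne k$. So \eqref{pt2} and \eqref{pair} give $|\mathsf e|\lesssim W_\nu^2$. By (1), $|\nabla^2\mathsf e|\lesssim W_\nu$. We interpolate between these bounds on unit balls in $q$, on which $W$ is constant up to a bounded factor.
\end{proof}

\subsection{Lemmas}

\begin{lemma}\label{lemN}
If $\partial_tg=i\Delta g+h$, then $\|g\|_{(t)}\lesssim\|g(t)\|+\|h\|_{(t)'}$. If $\|\eps_1\|_{(t)},\|\eps_2\|_{(t)}\le1$ and $|\sigma_1-\sigma_2|\le1$, then
\[
\|\cN(\sigma_1,\eps_1)-\cN(\sigma_2,\eps_2)\|_{(t)'}\lesssim\big(\|\eps_1\|_{(t)}+\|\eps_2\|_{(t)}\big)\Big(\|\eps_1-\eps_2\|_{(t)}+\sup_{[t,t+1]}|\sigma_1-\sigma_2|\Big).
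\]
The same estimates hold on shorter intervals.
\end{lemma}

\begin{proof}
There is a Strichartz admissible pair $(s_1,s_2)$ with $s_1\ge p-1$ and $s_2>d$; for $d=3$ this uses $p<5$. The first claim follows from $W^{1,s_2}\subset L^\infty$.

For the second, the matrix $P:=Df(\Psi+\eps)-Df(\Psi)$ satisfies
\[
|P|\lesssim(1+|\eps|^{p-2})|\eps|,\qquad|\nabla P|\lesssim(1+|\eps|^{p-2})(|\eps|+|\nabla\eps|).
\]
We have $\partial_\eps\cN=P$ and $\partial_\alpha\cN=PZ_\alpha-D^2f(\Psi)(\eps,Z_\alpha)$. Hence
\begin{align*}
\|(\partial_\eps\cN)g\|&\lesssim(1+\|\eps\|_{L^\infty}^{p-2})(\|\eps\|_{L^\infty}\|g\|+\|\eps\|\|g\|_{L^\infty}),\\
\|\partial_\alpha\cN\|&\lesssim(1+\|\eps\|_{L^\infty}^{p-2})\|\eps\|.
\end{align*}
We conclude by H\"older's inequality in time.
\end{proof}

\begin{lemma}\label{lemODE}
Let $\cA$ be a real matrix with $-1$ as a simple eigenvalue, all of whose other eigenvalues have nonnegative real parts. Let $\pi\neq0$ be a linear form with $\pi\cA=-\pi$, and let $0<s<1$. If $t^s\cR(t)$ is bounded on $[T,\infty)$ and $a_0\in\R$, then $t\dot X=\cA X+\cR$ has a unique solution with $t^sX$ bounded and $\pi X(T)=a_0$. It satisfies
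\[
\sup_{t\ge T}t^s(|X|+t|\dot X|)\lesssim\sup_{t\ge T}t^s|\cR|+T^s|a_0|.
\]
\end{lemma}

\begin{proof}
In the variable $\log t$, integrate the component $\pi X$ from $T$ and the other components from $\infty$.
\end{proof}

\section{Coercivity and the linearized flow}

\subsection{Coercivity}

We recall the following facts from \cite[Section 1.2]{Ngu}; see also \cite{DR,CMM}. There are $e_0>0$ and smooth, radial, exponentially decaying functions $Y^\pm\neq0$ such that $-iS''(Q)Y^\pm=\pm e_0Y^\pm$. Moreover, for all $g\in H^1$,
\begin{equation}\label{coer1}
\la S''(Q)g,g\ra\ge c\|g\|^2-C\Big(\sum_\pm\la g,iY^\pm\ra^2+|\la g,xQ\ra|^2+\la g,i\partial_\omega Q_\omega|_{\omega=1}\ra^2\Big).
\end{equation}
We set $Y_k^\pm:=e^{i\gamma_k}Y^\pm(\cdot-x_k)$ and $a^\pm=a^\pm(g):=(\la iY_k^\mp,g\ra)_{k\le N}$.

\begin{lemma}\label{coer}
For $g\in\cH_\sigma$ we have $\la Lg,g\ra\ge c\|g\|^2-C(|a^+|^2+|a^-|^2)$.
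\end{lemma}

\begin{proof}
Take smooth functions $\varphi_0,\dots,\varphi_N$ with $\sum\varphi_k^2=1$ and $|\nabla\varphi_k|\lesssim R^{-1}$. For $k\ge1$, we choose $\varphi_k$ equal to $1$ on $|x-x_k|\le R/4$ and supported in $|x-x_k|\le R/3$. Up to an error $O(R^{-1}+|b|)\|g\|^2$, the form $\la Lg,g\ra$ is the sum of $\|\varphi_0g\|^2$ and of the one-soliton forms evaluated at $\varphi_kg$. We apply \eqref{coer1} to each of them. Since $g\in\cH_\sigma$, the last two scalar products in \eqref{coer1} are $O(R^{-1}+|b|)\|g\|$.
\end{proof}

\subsection{Localized momentum and mass}

Let $\chi$ be smooth, equal to $1$ on $|x|\le1/4$ and supported in $|x|\le1/2$. Put $\chi_k:=\chi((x-x_k)/R)$, and define a vector indexed like $q$ by
\[
J(g):=\Big(\tfrac12\la-i\chi_k\nabla g,g\ra,\ -\tfrac12\la\chi_kg,g\ra\Big)_{k\le N}.
\]
Its differential in $g$ satisfies $|J'(g)h|\lesssim\|g\|\|h\|$.

\begin{lemma}\label{lemJ}
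Let $\sigma(t)$ be Lipschitz with $|\dot\sigma|\le1$, and put $\eta:=R^{-1}+|b|+|\dot\sigma|$. Let $g\in C_tH^1$ solve $\partial_tg+iLg=h\in L^1_{\rm loc}H^1$. Then
\begin{align*}
\frac d{dt}J(g)&=-\frac12\la(\nabla_qV)g,g\ra+J'(g)h+O(\eta\|g\|^2),\\
\dot a_k^\pm&=\pm e_0a_k^\pm+\la iY_k^\mp,h\ra+O(\eta\|g\|).
\end{align*}
\end{lemma}

\begin{proof}
By regularization, we may compute as if $g$ were smooth. The space and time derivatives of $\chi_k$ are $O(R^{-1})$. Integrating by parts, the term $-iLg$ contributes to the two components of $\frac d{dt}J(g)$
\begin{align*}
\la\chi_k\nabla g+\tfrac12(\nabla\chi_k)g,Lg\ra&=\tfrac12\la\chi_k(\nabla_xV)g,g\ra+O(R^{-1}\|g\|^2),\\
\la\chi_kg,iLg\ra&=-\tfrac12\la\chi_k(iV-Vi)g,g\ra+O(R^{-1}\|g\|^2).
\end{align*}
Translation and gauge covariance give $\nabla_xV=-\sum_j\nabla_{x_j}V$ and $iV-Vi=\sum_j\partial_{\gamma_j}V$. The $j$-th terms are $O(\zeta_j)$. So after multiplication by $\chi_k$ only the term $j=k$ remains, up to $O(R^{-1})$ in $L^\infty$. This proves the first formula. The second follows from $LY_k^\mp=\mp e_0iY_k^\mp+O(\eta)$ and $\partial_tY_k^\mp=O(\eta)$ in $L^2$.
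\end{proof}

\subsection{The linear problem along a slow path}

Fix $\rho\in[1.1,2]$ and $C_0>0$. We say that a Lipschitz path $\sigma$ on $[T,\infty)$ is \emph{$\rho$-slow} if
\begin{equation}\label{slow}
W_\nu\le C_0t^{-\rho},\qquad|b|\le\frac{C_0}t,\qquad|\dot b|+|\dot q-\hat b|\le\frac{C_0}{t\log t}.
\end{equation}
Along such a path $|\dot\sigma|\lesssim1/t$ and $\eta\lesssim1/\log t$. Constants may depend on $C_0$, but not on $T$.

\begin{proposition}\label{linear}
Let $T$ be large, let $\sigma$ be $\rho$-slow, and let $\frac1{10}\le s\le2$. Assume that
\[
B_0:=\sup_{t\ge T}t^s\big(\|H\|+t\|\dot H\|+t\|h\|_{(t)'}\big)<\infty .
\]
Then for each $a\in\R^N$ the problem
\begin{equation}\label{lin}
g(t)\in\cH_{\sigma(t)},\qquad\partial_tg+iLg-iH-h\in\cZ_{\sigma(t)}
\end{equation}
has a unique solution $g\in C([T,\infty);H^1)$ with $[g]_s<\infty$ and $a^-(g(T))=a$. It satisfies $[g]_s\lesssim B_0+T^s|a|$.
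\end{proposition}

\begin{proof}
{\bf Step 1. The multipliers.} Replacing $iH$ by $\Pi(iH)$ changes $B_0$ by at most a constant factor. So we may assume $\la H,Z_\alpha\ra=0$. Write the equation as $\partial_tg+iLg=iH+h+\sum\ell_\beta Z_\beta$. The orthogonality is preserved if and only if
\begin{equation}\label{mult}
\sum_\beta\Omega_{\alpha\beta}\ell_\beta=\la LZ_\alpha-i\dot Z_\alpha,g\ra-\la iZ_\alpha,h\ra .
\end{equation}
Thus \eqref{lin} is a bounded perturbation of the free equation in $H^1$, and it can be solved in both time directions from any datum in $\cH_\sigma$. By \eqref{ident} and \eqref{slow},
\begin{equation}\label{mult2}
|\la Lg,Z_\alpha\ra|\lesssim t^{-1}\|g\|,\qquad|\ell|\lesssim\|h\|+t^{-1}\|g\| .
\end{equation}

{\bf Step 2. A priori estimate.} Let $g$ be a solution between $T$ and $T'\le\infty$, with $B:=\sup t^s\|g(t)\|<\infty$. If $T'<\infty$, we assume that
\begin{equation}\label{final}
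g(T')=\Pi\sum_kc_kY_k^-\qquad\text{for some }c\in\R^N.
\end{equation}
Below, $o(1)$ tends to zero as $T\to\infty$. Consider
\[
\mathcal F:=\tfrac12\la Lg,g\ra-\la H,g\ra-\hat b\cdot J(g).
\]
The derivative of the first two terms is
\[
\Big\la Lg-H,\,h+\sum\ell_\beta Z_\beta\Big\ra-\la\dot H,g\ra-\tfrac12\la\dot Vg,g\ra .
\]
By \eqref{slow}, $\dot V=\hat b\cdot\nabla_qV+O(1/(t\log t))$ in $L^\infty$. By Lemma \ref{lemJ}, the main part of $\frac12\la\dot Vg,g\ra$ cancels with the derivative of $\hat b\cdot J(g)$. Using \eqref{mult2}, we obtain
\begin{equation}\label{dF}
|\dot{\mathcal F}|\lesssim\frac{\|g\|^2}{t\log t}+\|g\|\big(\|\dot H\|+t^{-1}\|H\|\big)+(\|g\|+\|H\|)\|h\| .
\end{equation}

If $T'=\infty$, then $\mathcal F$ and $a^+$ tend to zero at infinity. Let $T'<\infty$. For a single soliton at rest, \eqref{ident} gives $(iS''(Q))^2Z_\alpha=0$, and hence $\la iZ_\alpha,Y^-\ra=0$. Therefore $g(T')=\sum c_kY_k^-+o(1)|c|$. Since $\la S''(Q)Y^-,Y^-\ra=-e_0\la iY^-,Y^-\ra=0$, at time $T'$ we have
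\[
\mathcal F\le o(1)\|g\|^2+\|H\|\|g\|,\qquad|a^+|\le o(1)\|g\|.
\]
In both cases, we integrate \eqref{dF} and the equation for $a^+$ backward from $T'$, and the equation for $a^-$ forward from $T$. This gives
\[
t^{2s}\mathcal F(t)\le o(1)B^2+CB_0(B+B_0),\qquad t^s|a^\pm(t)|\le o(1)B+C\big(B_0+T^s|a^-(T)|\big).
\]
Lemma \ref{coer} now yields
\begin{equation}\label{apriori}
B\lesssim B_0+T^s|a^-(T)|,
\end{equation}
uniformly in $T'$. For $T'=\infty$, Lemma \ref{lemN} gives $[g]_s\lesssim B+B_0$. This proves the estimate and the uniqueness.

{\bf Step 3. Existence.} For finite $T'$, solve backward from \eqref{final}. The map $c\mapsto a^-(T)$ is affine from $\R^N$ to $\R^N$. Its linear part is injective, by \eqref{apriori} with $B_0=0$. So we can choose $c$ such that $a^-(T)=a$. As $T'\to\infty$, the values $g(T)$ have a weak limit point in $H^1$. The flow is affine and continuous, hence weakly continuous. Therefore the solution starting from this limit satisfies \eqref{apriori} on $[T,\infty)$.
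\end{proof}

\section{Modulation}

We look for solutions of the form $u=e^{it}(\Psi(\sigma(t))+\eps(t))$ with $\eps(t)\in\cH_{\sigma(t)}$. By \eqref{ident}, the equation \eqref{NLS} is equivalent to
\begin{equation}\label{P}
\partial_t\eps+i L\eps=iG+i\cN-\sum_\beta\ell'_\beta Z_\beta
\end{equation}
with $\ell'=\dot\sigma-\Xi$. When the coefficients $\ell'$ are left free, we call \eqref{P}, together with $\eps\in\cH_\sigma$, the \emph{projected equation}.

\subsection{Equations for the parameters}

For small $\eps\in H^1$, put $\Gamma_{\alpha\beta}:=\la i\partial_\beta Z_\alpha,\eps\ra$ and define $\ell(\sigma,\eps)$ by
\begin{equation}\label{ell}
\sum_\beta(\Omega-\Gamma)_{\alpha\beta}\,\ell_\beta=\la Z_\alpha,G+\cN\ra+\la\partial_\alpha G,\eps\ra .
\end{equation}

\begin{lemma}\label{modeq}
Let $\eps$ be a small solution of the projected equation. Then $e^{it}(\Psi+\eps)$ solves \eqref{NLS} if and only if $\dot\sigma=\Xi+\ell(\sigma,\eps)$.
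\end{lemma}

\begin{proof}
Differentiating $\la iZ_\alpha,\eps\ra=0$ and using \eqref{ident}, we find $\Omega(\ell'-\ell)=\Gamma(\dot\sigma-\Xi-\ell)$. Since $\Omega$ and $\Omega-\Gamma$ are invertible, $\ell'=\dot\sigma-\Xi$ holds exactly when $\ell=\dot\sigma-\Xi$.
\end{proof}

We write the equation $\dot\sigma=\Xi+\ell$ as
\begin{equation}\label{ODE}
\dot q=\hat b+\cE_q(\sigma,\eps),\qquad\sM\dot b=\nabla U(q)+\cE_b(\sigma,\eps).
\end{equation}
This defines $\cE=(\cE_q,\cE_b)$.

\begin{lemma}\label{lemE}
Let $\mu:=W_\nu+\|\eps\|$. Then $|\ell|\lesssim W_\nu+\|\eps\|^2$ and
\begin{gather}
|\cE_q|\lesssim|b|^2+W_\nu+\|\eps\|^2,\label{E1}\\
\cE_b=\tfrac12\la(\nabla_qV)\eps,\eps\ra+O\big((|b|+\mu)(W_\nu+\|\eps\|^2)\big).\label{E2}
\end{gather}
Moreover,
\begin{equation}\label{E3}
\begin{gathered}
|\partial_q\cE_q|+|\partial_b\cE_b|+\|\partial_\eps\cE\|_{H^{-1}}\lesssim\mu,\\
|\partial_b\cE_q|\lesssim|b|+\mu,\qquad|\partial_q\cE_b|\lesssim\mu(|b|+\mu^{1/2}).
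\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Taylor's formula gives
\begin{equation}\label{taylor}
|\cN|+|\partial_\sigma\cN|\lesssim|\eps|^2+|\eps|^p,\qquad\big|\cN-\tfrac12D^2f(\Psi)(\eps,\eps)\big|\lesssim|\eps|^3+|\eps|^p .
\end{equation}
Since $D^2f=D^3F$ is symmetric, $\la Z_\alpha,\cN\ra=\frac12\la(\partial_\alpha V)\eps,\eps\ra+O(\|\eps\|^3)$. The bound on $\ell$, \eqref{E1} and \eqref{E2} now follow from \eqref{ell}, \eqref{Omega} and Lemma \ref{key}.

Next, $\ell(\sigma,\eps)-\ell(\sigma,0)$ and its derivative in $\sigma$ are $O(\mu\|\eps\|)$, and its derivative in $\eps$ is $O(\mu)$. By Lemma \ref{key} (1), $\ell(\sigma,0)$ and its first two derivatives are $O(W_\nu)$. So the change of $\partial_q\ell(\sigma,0)$ between $b=0$ and $b$ is $O(|b|W_\nu)$. At $b=0$ and $\eps=0$, \eqref{Omega} and Lemma \ref{key} (3) give $|\partial_q\cE_b|\lesssim W_\nu^{3/2}$. This proves \eqref{E3}.
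\end{proof}

\subsection{Solution of the projected equation}

\begin{proposition}\label{LS}
There are $c_0,c_1>0$ such that the following holds for large $T$. Let $\sigma$ be $\rho$-slow and $|a|\le c_1/T$. Then the projected equation has a unique solution $\eps=\eps[\sigma,a]$ with $[\eps]_1\le c_0$ and $a^-(\eps(T))=a$. It satisfies
\begin{equation}\label{LS1}
[\eps]_\rho\lesssim1+T^\rho|a| .
\end{equation}
If $\sigma_1,\sigma_2$ are $\rho$-slow, $|\sigma_1-\sigma_2|\le1$, $|a_1|,|a_2|\le T^{-\rho}$ and $\frac1{10}\le s\le\rho$, then
\begin{equation}\label{LS2}
\big[\eps[\sigma_1,a_1]-\eps[\sigma_2,a_2]\big]_s\lesssim\sup_{t\ge T}t^{s+1-\rho}|\sigma_1-\sigma_2|+T^s|a_1-a_2| .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{key}, $\|G\|+t\|\dot G\|\lesssim t^{-\rho}$. Given $\eps$ with $[\eps]_1\le c_0$, let $\mathcal T\eps$ be the solution in Proposition \ref{linear} with $H=G$ and $h=i\cN(\sigma,\eps)$. Lemma \ref{lemN} gives
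\[
[\mathcal T\eps]_1\lesssim T^{1-\rho}+c_0^2+c_1,\qquad[\mathcal T\eps-\mathcal T\tilde\eps]_1\lesssim c_0[\eps-\tilde\eps]_1 .
\]
So $\mathcal T$ is a contraction of the ball if $c_1\ll c_0\ll1$. In the same way, $[\mathcal T\eps]_\rho\lesssim1+T^\rho|a|+c_0[\eps]_\rho$. Applying this to the iterates $\mathcal T^n0$, we get \eqref{LS1}.

For \eqref{LS2}, let $\eps_j:=\eps[\sigma_j,a_j]$. By \eqref{LS1}, \eqref{mult} and Lemma \ref{lemN}, both $\|\eps_j\|_{(t)}$ and the $L^1(t,t+1)$ norm of the coefficients $\ell'$ in \eqref{P} are $O(t^{-\rho})$. We decompose, with respect to $\sigma_1$,
\[
\eps_1-\eps_2=g+\sum_\beta c_\beta Z_\beta,\qquad g\in\cH_{\sigma_1}.
\]
Since $\eps_j\in\cH_{\sigma_j}$, we have $|c|\lesssim t^{-\rho}|\sigma_1-\sigma_2|$. Now subtract the two equations \eqref{P}. The terms $\dot c_\beta Z_\beta$ belong to $\cZ_{\sigma_1}$, and $\|(\partial_t+iL)Z_\beta\|\lesssim1$. The quantities $V\in W^{1,\infty}$ and $Z_\beta\in H^1$ are Lipschitz in $\sigma$. Using also Lemmas \ref{key} and \ref{lemN}, we see that $g$ solves \eqref{lin} along $\sigma_1$ with $H=0$ and
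\[
\|h\|_{(t)'}\lesssim t^{-\rho}\Big(\sup_{[t,t+1]}|\sigma_1-\sigma_2|+\|\eps_1-\eps_2\|_{(t)}\Big).
\]
Moreover, $a^-(g(T))=a_1-a_2+O(T^{-\rho}|\sigma_1(T)-\sigma_2(T)|)$. Proposition \ref{linear} gives \eqref{LS2} with an extra term $CT^{1-\rho}[\eps_1-\eps_2]_s$ on the right. This term is finite and can be absorbed.
\end{proof}

If $\sigma$ is $\rho$-slow and $\|\eps\|\lesssim t^{-\rho}$, then Lemma \ref{lemE} gives
\begin{equation}\label{Esmall}
|\cE_q|\lesssim t^{-\rho},\qquad|\cE_b|\lesssim t^{-1-\rho}.
\end{equation}

\section{Proof of the logarithmic law}

Let $u$ be an $N$-cluster. The Jacobian of $\sigma\mapsto(\la iZ_\alpha,w-\Psi\ra)_\alpha$ is $\Gamma-\Omega$, which is uniformly invertible when $w$ is close to $\Psi$. By the implicit function theorem, the decomposition $w=\Psi+\eps$ with $\eps\in\cH_\sigma$ exists, is locally unique, and is Lipschitz in $w$. Hence for large $t$
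\[
u=e^{it}(\Psi(\sigma)+\eps),\qquad\eps\in\cH_\sigma,\qquad\delta^2:=W+|b|^2+\|\eps\|^2\to0 .
\]
The path $\sigma$ is $C^1$ because $u\in C^1_tH^{-1}$. The new $x_k,\gamma_k$ differ from those in \eqref{cluster} by $o(1)$. The equations \eqref{P} and \eqref{ODE} hold. In this section $o(\cdot)$ refers to $t\to\infty$. Note that $W_\nu\lesssim\delta^{1.98}$.

\subsection{Estimate of the parameters}

\begin{lemma}\label{lem51}
We have $\delta^2\approx W$ and
\begin{equation}\label{energy}
K(b)+c\|\eps\|^2\le U+o(W).
\end{equation}
Moreover, $|\dot b|\lesssim W$, and $\tilde b:=b+\sM^{-1}J(\eps)=b+O(W)$ satisfies
\begin{equation}\label{ODE2}
\dot q=\hat b+o(W^{1/2}),\qquad\sM\dot{\tilde b}=\nabla U+o(W).
\end{equation}
\end{lemma}

\begin{proof}
The action is conserved, and letting $t\to\infty$ shows that $S(u)=NS(Q)$. By \eqref{ident} and the orthogonality, $\la S'(\Psi),\eps\ra=-\la G,\eps\ra=o(\delta^2)$. Thus Lemma \ref{key} (2) gives
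\[
0=K-U+\tfrac12\la L\eps,\eps\ra+o(\delta^2).
\]
With $a:=(a^+(\eps),a^-(\eps))$, Lemma \ref{coer} yields
\begin{equation}\label{en0}
K+c\|\eps\|^2\le U+C|a|^2+o(\delta^2),\qquad\text{and so}\qquad\delta\lesssim W^{1/2}+|a| .
\end{equation}

We claim that $\tilde a:=W^{-1/2}a$ tends to zero. Since $\dot q\to0$, we have $\dot W=o(W)$, and so $\tilde a$ grows subexponentially. By Lemma \ref{lemJ}, \eqref{taylor} and \eqref{en0},
\[
|\dot{\tilde a}^\pm\mp e_0\tilde a^\pm|\le\epsilon_T(1+|\tilde a|)\qquad(t\ge T),
\]
where $\epsilon_T\to0$ as $T\to\infty$. We integrate $\tilde a^+$ from $\infty$ and $\tilde a^-$ from $T$. The finite quantity $B(t):=\sup_{t'\ge T}e^{-e_0|t-t'|/2}|\tilde a(t')|$ then satisfies
\[
B(t)\le e^{-e_0(t-T)/2}|\tilde a(T)|+C\epsilon_T(1+B(t)).
\]
Hence $\limsup|\tilde a|\lesssim\epsilon_T$ for all large $T$, which proves the claim. Now \eqref{en0} gives $\delta^2\approx W$ and \eqref{energy}.

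The bound on $\dot b$ and the first formula in \eqref{ODE2} follow from Lemma \ref{lemE}. For the second, we apply Lemma \ref{lemJ} to \eqref{P}. This is allowed because $u\in L^{p-1}_{\rm loc}L^\infty$ by the local theory. The quadratic term in Lemma \ref{lemJ} cancels the one in \eqref{E2}, and $G$ and $\ell$ contribute $o(W)$. It remains to check that $J'(\eps)(i\cN)=O(\|\eps\|^3)$. By \eqref{taylor}, this is clear except for the term $\la\chi_k\nabla\eps,\cN\ra$. Put
\[
\tilde F:=F(\Psi+\eps)-F(\Psi)-f(\Psi)\cdot\eps-\tfrac12V\eps\cdot\eps=O(|\eps|^3+|\eps|^{p+1}).
\]
Then $\cN\cdot\nabla\eps=\nabla\tilde F-(\cN-\frac12D^2f(\Psi)(\eps,\eps))\cdot\nabla\Psi$. An integration by parts and \eqref{taylor} finish the proof.
\end{proof}

\subsection{Two monotonicity formulas}

\begin{proposition}\label{prop52}
We always have $W\gtrsim t^{-2}$. If $|\nabla U|\ge c_2W$ for some $c_2>0$ and all large $t$, then
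\[
W\approx t^{-2},\qquad|b|\approx t^{-1},\qquad\|\eps\|_{(t)}\lesssim t^{-1.98}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem51}, $|\frac d{dt}W^{-1/2}|\lesssim1$. This gives $W\gtrsim t^{-2}$ and
\begin{equation}\label{low}
\int_t^\infty W\,dt'\gtrsim W(t)^{1/2}.
\end{equation}

Let $\mathsf X_k(t)$ be the vectors of Lemma \ref{dil}, let $\tilde v_k$ be the velocity components of $\tilde b$, and put $r_{jk}:=|x_j-x_k|$. We define
\[
\mathcal D_1:=m\sum_k\mathsf X_k\cdot\tilde v_k,\qquad\mathcal D_2:=-\frac{\sM\tilde b\cdot\nabla U}W .
\]
Both are $O(|\tilde b|)$, so they tend to zero. By \eqref{ODE2} and Lemma \ref{dil},
\[
\dot{\mathcal D}_1=\sum_{j<k}I'(r_{jk})\cos(\gamma_j-\gamma_k)\frac{(x_j-x_k)\cdot(\mathsf X_j-\mathsf X_k)}{r_{jk}}+o(W).
\]
Pairs with $r_{jk}>R+\sqrt R$ contribute $o(W)$ to this sum and to $U$. For the other pairs, the fraction equals $r_{jk}/R=1+o(1)$. Thus $\dot{\mathcal D}_1=-U+o(W)$.

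Next, $\frac d{dt}(\nabla U/W)=O(|\dot q|)$. So \eqref{ODE2} and \eqref{energy} give
\[
\dot{\mathcal D}_2\le-\frac{|\nabla U|^2}W+CK+o(W)\le-c_2^2W+CU+o(W).
\]
Therefore $\frac d{dt}(\mathcal D_2+C\mathcal D_1)\le-c_2^2W/2$ for large $t$, and
\[
\int_t^\infty W\,dt'\lesssim|\tilde b(t)|\lesssim W(t)^{1/2}.
\]
Together with \eqref{low}, this shows that $(\int_t^\infty W)^{-1}$ has derivative $\approx1$. Hence $W\approx t^{-2}$ and $|b|\approx|\tilde b|\approx t^{-1}$.

By \eqref{ODE2}, $\frac d{dt}(U-K(\tilde b))=o(t^{-3})$. So $U-K(\tilde b)=o(t^{-2})$, and \eqref{energy} improves to $\|\eps\|=o(t^{-1})$. Lemma \ref{lemN}, applied to \eqref{P} with a continuity argument on $[t,t+1]$, gives $\|\eps\|_{(t)}=o(t^{-1})$. By Lemma \ref{lemE}, the path $\sigma$ is $1.98$-slow for some $C_0$. Thus, for large $T$, $\eps$ is the solution of Proposition \ref{LS}, and \eqref{LS1} gives the last bound.
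\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $W\approx I(r_{\min})$ and $I(\Lambda(t))\approx t^{-2}$. So Proposition \ref{prop52} gives the upper bound. It also gives case (1), unless $|\nabla U|/W\to0$ along some sequence $t_n\to\infty$.

In the latter case, we pass to a subsequence along which the phases converge modulo $2\pi$ and $I(r_{jk})/W\to c_{jk}$. Then $\sum_{j<k}c_{jk}=1$, and $r_{jk}=r_{\min}+O(1)$ whenever $c_{jk}>0$. Choose a connected component of the graph $\{c_{jk}>0\}$ which has at least one edge. After a further extraction, its relative positions divided by $r_{\min}$ converge. The limit of $\nabla U/W$ is the left side of \eqref{bal}. This is case (2).

Suppose that a balanced configuration has at most three points. No point has exactly one edge of positive weight, since \eqref{bal} would make a cosine and a sine of the same angle vanish. So the edges of positive weight form an equilateral triangle. The two edges at each vertex are linearly independent, so all three phase differences are odd multiples of $\pi/2$. This is impossible, because their sum is zero.

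Finally, take the scalar product of the first relation in \eqref{bal} with $\xi_j$ and sum over $j$. We get $\sum c_{jk}\cos(\theta_k-\theta_j)=0$. So the cosines cannot all be positive.
\end{proof}

\section{Proof of the classification}

\subsection{Asymptotic behavior}

Let $u$ be a $2$-cluster and $\rho=1.98$. As just shown, Proposition \ref{prop52} applies, so \eqref{Esmall} holds. Put
\[
z:=x_2-x_1=rn\quad(|n|=1),\qquad w:=v_2-v_1,\qquad\phi:=\gamma_2-\gamma_1,\qquad\theta:=\lambda_2-\lambda_1 .
\]
Then $I(r)\approx t^{-2}$, $r\approx\log t$, and \eqref{ODE} gives
\begin{equation}\label{two}
\begin{aligned}
\dot z&=2w+O(t^{-\rho}),&m\dot w&=2I'(r)\cos\phi\;n+O(t^{-1-\rho}),\\
\dot\phi&=\theta+O(t^{-\rho}),&\kappa\dot\theta&=-2I(r)\sin\phi+O(t^{-1-\rho}).
\end{aligned}
\end{equation}

{\bf Step 1. Center and direction.} The sums $v_1+v_2$ and $\lambda_1+\lambda_2$ tend to zero and have derivatives $O(t^{-1-\rho})$. So they are $O(t^{-\rho})$. Hence $x_1+x_2$ and $\gamma_1+\gamma_2$ converge, with error $O(t^{1-\rho})$.

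The angular momentum $z\wedge w$ tends to zero and has derivative $O(t^{-1-\rho}\log t)$. Thus $|n\wedge w|\lesssim t^{-\rho}$ and $|\dot n|\lesssim t^{-\rho}/\log t$. It follows that $n$ converges to a unit vector $e$, and $|z-re|\lesssim t^{1-\rho}$.

{\bf Step 2. The phase.} We have $\frac d{dt}(K-U)=O(t^{-2-\rho})$ and $K-U\to0$. With $w_0:=w\cdot n$, Step 1 gives
\begin{equation}\label{en2}
\frac m2w_0^2+\frac\kappa4\theta^2=I(r)\cos\phi+O(t^{-1-\rho}).
\end{equation}
The left side is $\approx t^{-2}$, because $|b|\approx t^{-1}$. So $\cos\phi\ge c>0$. Adding a multiple of $2\pi$ to $\gamma_2$, we may assume $|\phi|<\pi/2$. By \eqref{two}, $-\dot w_0\approx t^{-2}$, and therefore $\dot r\approx w_0\approx t^{-1}$. Consider the bounded function
\[
P:=\frac{\kappa\theta^2}{4I(r)}+1-\cos\phi\approx t^2\theta^2+\phi^2 .
\]
From \eqref{two} we get
\begin{align*}
\dot P&=-\frac{\kappa I'(r)\dot r}{4I(r)^2}\theta^2+O(t^{-\rho}P^{1/2})\ge ct\theta^2-Ct^{-\rho}P^{1/2},\\
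-\frac d{dt}(t\theta\phi)&\ge ct^{-1}\phi^2-Ct\theta^2-Ct^{-\rho}P^{1/2}.
\end{align*}
For small $c_3>0$, the function $\tilde P:=P-c_3t\theta\phi\approx P$ therefore satisfies
\[
\dot{\tilde P}\ge c_4t^{-1}\tilde P-C_4t^{-\rho}\tilde P^{1/2}
\]
with some $c_4,C_4>0$. If $\tilde P^{1/2}>2C_4c_4^{-1}t^{1-\rho}$ at some large time, then this inequality persists, and $\tilde P$ grows at least like $t^{c_4/2}$. That is impossible. Hence $|\phi|+t|\theta|\lesssim t^{1-\rho}$.

{\bf Step 3. The distance.} Now \eqref{en2} gives $\dot r=(8I(r)/m)^{1/2}(1+O(t^{1-\rho}))$. The inverse function $\tau$ of $r_*$ thus satisfies $\tau(r(t))=t+O(t^{2-\rho})$. Since $\tau'\approx\tau$, we obtain $r=r_*+O(t^{1-\rho})$ and $w_0=\dot r_*/2+O(t^{-\rho})$. This proves the estimate in Theorem \ref{thm1} (1).

Let $\sigma_*=(q_*,b_*)$ be the path with
\[
x_2=-x_1=\tfrac12r_*e_1,\qquad v_2=-v_1=\tfrac14\dot r_*e_1,\qquad\gamma_k=\lambda_k=0 .
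\]
It solves \eqref{ODE} with $\cE=0$. Put $X:=(q-q_*,\,t(b-b_*))$. By Steps 1--3 and \eqref{ODE}, every normalized $2$-cluster satisfies
\begin{equation}\label{norm}
|X|+t|\dot X|\lesssim t^{-0.98},\qquad\|\eps\|_{(t)}\lesssim t^{-1.98}.
\end{equation}

\subsection{Existence and uniqueness}

By Lemma \ref{lemI} and \eqref{rstar}, the quadratic form $t^2\nabla^2U(q_*)$ equals $\frac m2((z\cdot e_1)^2-\phi^2)$ up to $O(1/\log t)$. So \eqref{ODE} takes the form
\begin{equation}\label{X}
t\dot X=\cA X+\cR,\qquad\cR=\cR_0(t,X)+(t\cE_q,\ t^2\sM^{-1}\cE_b),
\end{equation}
where $\cA$ is a constant matrix, $\cR_0(t,0)=0$ and $|\partial_X\cR_0|\lesssim|X|+1/\log t$. The linear system $t\dot X=\cA X$ splits into scalar equations $t^2\ddot y=c\,y$, with the following constants:
\begin{itemize}
\item $c=2$ for $z\cdot e_1$, with exponents $-1$ and $2$;
\item $c=-m/\kappa$ for $\phi$, with two exponents of positive real part;
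\item $c=0$ for $x_1+x_2$, $\gamma_1+\gamma_2$ and the other components of $z$, with exponents $0$ and $1$.
\end{itemize}
Thus Lemma \ref{lemODE} applies, and $\pi$ involves only the $e_1$-components of $z$ and $w$.

Let $\cB$ be the set of Lipschitz functions on $[T,\infty)$ with $|X|+t|\dot X|\le t^{-1/2}$. It is complete for the norm $|X|_*:=\sup t^{1/2}|X|$. The corresponding paths $\sigma$ are $1.9$-slow with a fixed $C_0$. For a small constant $c_5$, let
\[
\mathcal O_T:=\{(a_0,a)\in\R\times\R^2:\ |a_0|<c_5T^{-1/2},\ |a_1|,|a_2|<\tfrac12T^{-1.9}\}.
\]
Fix $(a_0,a)\in\mathcal O_T$. For $X\in\cB$, we compute $\cR$ with $\eps=\eps[\sigma,a]$, taking $\rho=1.9$. Let $\mathcal TX$ be the solution given by Lemma \ref{lemODE} with $s=1/2$ and datum $a_0$.

By \eqref{LS1} and \eqref{Esmall}, $|\cR|\lesssim t^{-0.9}+t^{-1/2}/\log t$. So $\mathcal T$ maps $\cB$ to itself if $c_5$ is small and $T$ is large. Now take two elements of $\cB$ and two sets of data, and denote differences by $\triangle$. By \eqref{E3}, and by \eqref{LS2} with $s=1$,
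\[
|\triangle\cR|\lesssim\frac{|\triangle X|}{\log t}+t^{0.1}\|\triangle\eps\|,\qquad[\triangle\eps]_1\lesssim|\triangle X|_*+T|\triangle a| .
\]
Consequently,
\[
|\triangle\mathcal TX|_*\lesssim\frac{|\triangle X|_*}{\log T}+T^{1/2}|\triangle a_0|+T|\triangle a| .
\]
So $\mathcal T$ has a unique fixed point, which is Lipschitz in $(a_0,a)$.

By Lemma \ref{modeq}, the fixed point gives a solution $u=e^{it}(\Psi+\eps)$ of \eqref{NLS}, and $u$ is a normalized $2$-cluster. We define $\Phi_T(a_0,a):=u(T)$. This map is Lipschitz. Its inverse is also Lipschitz, since $a_0=\pi X(T)$ and $a=a^-(\eps(T))$ are read off from the decomposition of $u(T)$.

Conversely, let $u$ be a normalized $2$-cluster. By \eqref{norm}, for all large $T$ we have $X\in\cB$, $[\eps]_1\le c_0$ and $(a_0,a):=(\pi X(T),a^-(\eps(T)))\in\mathcal O_T$. Hence $\eps=\eps[\sigma,a]$, the function $X$ is the fixed point, and $u(T)=\Phi_T(a_0,a)$.

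Finally, let $O$ be an orthogonal map fixing $e_1$. Then $u(t,Ox)$ is a normalized $2$-cluster. It has the same $(a_0,a)$ as $u$, by the form of $\pi$ and because $Y^+$ is radial. So it coincides with $u$. This completes the proof of Theorem \ref{thm1}. \qed

\section{Construction of the anomalous cluster}

We prove Theorem \ref{thm3}. Let $N=7$ and $\rho=1.14$.

{\bf Step 1. Symmetric parameters.} The group of orthogonal maps preserving the hexagon acts on $\sigma$, with the corresponding permutation of the labels $1,\dots,6$. Its fixed points are given by
\begin{align*}
x_k&=rn_k,&v_k&=wn_k,&\gamma_k&=\bar\gamma-\tfrac17\psi,&\lambda_k&=\bar\lambda-\tfrac17\theta\qquad(k\le6),\\
x_7&=0,&v_7&=0,&\gamma_7&=\pi+\bar\gamma+\tfrac67\psi,&\lambda_7&=\bar\lambda+\tfrac67\theta,
\end{align*}
with six real parameters $r,w,\bar\gamma,\bar\lambda,\psi,\theta$. For a slow path of this form, $\eps[\sigma,0]$ is invariant under the group, by uniqueness. So the right side of \eqref{ODE} is tangent to this family.

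There are six spokes and six sides of length $r$, six pairs at distance $\sqrt3r$, and three pairs at distance $2r$. Therefore
\[
U=6I(r)(1-\cos\psi)+6\Theta(r),\qquad\Theta(r):=I(\sqrt3r)+\tfrac12I(2r).
\]
By \eqref{LS1} and \eqref{Esmall}, the system \eqref{ODE} with $\eps=\eps[\sigma,0]$ reads
\begin{equation}\label{hex}
\begin{aligned}
\dot r&=2w+O(t^{-\rho}),&m\dot w&=\Theta'(r)+I'(r)(1-\cos\psi)+O(t^{-1-\rho}),\\
\dot\psi&=\theta+O(t^{-\rho}),&\kappa\dot\theta&=7I(r)\sin\psi+O(t^{-1-\rho}),\\
\dot{\bar\gamma}&=\bar\lambda+O(t^{-\rho}),&\dot{\bar\lambda}&=O(t^{-1-\rho}).
\end{aligned}
\end{equation}

{\bf Step 2. The reference trajectory.} Define $\bar r(t)$ by $\int_0^{\bar r}(m/4\Theta)^{1/2}dr=t$, and put $\bar w:=\dot{\bar r}/2$. Then $m\dot{\bar w}=\Theta'(\bar r)$. By Lemma \ref{lemI},
\[
\Theta^{(j)}(\bar r)=(-\sqrt3)^j\frac m{3t^2}\Big(1+O\Big(\frac1{\log t}\Big)\Big)\quad(j\le3),\qquad\sqrt3\,\bar r=\Lambda+\mathrm{const}+o(1).
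\]
In particular $I(\bar r)=t^{-2/\sqrt3+o(1)}$. Since $(1-\nu)\cdot2/\sqrt3>1.143$, we have $I(\bar r)^{1-\nu}\le t^{-\rho}$ for large $t$. The function $k(t):=(7I(\bar r)/\kappa)^{1/2}$ satisfies $t^{-0.58}\le k\le t^{-0.57}$ and $|\dot k|\lesssim k/t$.

We use the unknowns
\[
X:=\big(r-\bar r,\ t(w-\bar w),\ \bar\gamma,\ t\bar\lambda\big),\qquad\psi_\pm:=\psi\pm\theta/k .
\]
Let $\cB$ be the set of Lipschitz functions $(X,\psi_+,\psi_-)$ on $[T,\infty)$ such that
\[
|X|+t|\dot X|\le t^{-1/10},\qquad|\psi_\pm|+k^{-1}|\dot\psi_\pm|\le t^{-1/2}.
\]
It is convex, and it is compact for locally uniform convergence. On $\cB$ we have $W\approx I(\bar r)$, $|b|\lesssim t^{-1}$ and $|\dot b|+|\dot q-\hat b|\lesssim t^{-1.07}$. So its elements define $\rho$-slow paths with a fixed $C_0$.

{\bf Step 3. The fixed point.} On $\cB$, we write \eqref{hex} as
\[
t\dot X=\cA X+\cR,\qquad\dot\psi_\pm=\pm k\psi_\pm+\cR_\pm .
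\]
Here $\cA$ corresponds to the equations $t^2\ddot y=2y$ for $y=r-\bar r$ and $\ddot{\bar\gamma}=0$. Its eigenvalues are $-1,2,0,1$. The remainders satisfy
\begin{align*}
|\cR|&\lesssim t^{1-\rho}+t^2I(\bar r)\psi^2+\frac{|X|}{\log t}+|X|^2\lesssim\frac{t^{-1/10}}{\log t},\\
\frac{|\cR_\pm|}k&\lesssim\frac{t^{-\rho}}k+\frac{t^{-1-\rho}}{k^2}+|X||\psi|+|\psi|^3+\frac{|\theta|}{tk^2}\lesssim t^{-0.56}.
\end{align*}
Given an element of $\cB$, we compute these remainders and define a new element. The new $X$ is given by Lemma \ref{lemODE} with $s=1/10$ and $a_0=0$. The new $\psi_\pm$ are
\[
\psi_+(t)=-\int_t^\infty e^{-\int_t^{t'}k}\,\cR_+(t')\,dt',\qquad\psi_-(t)=\int_T^te^{-\int_{t'}^tk}\,\cR_-(t')\,dt' .
\]
Since $tk(t)\to\infty$, they satisfy $|\psi_\pm|+k^{-1}|\dot\psi_\pm|\lesssim t^{-0.56}$. Hence for large $T$ we have defined a map from $\cB$ to itself.

This map is continuous. Indeed, we use \eqref{LS2} with $s=1/10$, for which $s+1-\rho<0$. It shows that locally uniform convergence in $\cB$ implies uniform convergence of $\eps[\sigma,0]$ in $H^1$. Dominated convergence then applies to the integrals defining the map.

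By the Schauder--Tychonoff theorem there is a fixed point. By Lemma \ref{modeq}, $u=e^{it}(\Psi+\eps)$ solves \eqref{NLS} on $[T,\infty)$. The bounds defining $\cB$ and $\|\eps\|\lesssim t^{-\rho}$ give the estimate in Theorem \ref{thm3}. \qed

\appendix
\section{A bounded dilation field}

The following construction is in the spirit of Graf's vector field in many-body scattering \cite{Graf}.

\begin{lemma}\label{dil}
Let $x_1(t),\dots,x_N(t)\in\R^d$ be $C^1$ curves with $W$ small, and let $R=\log(1/W)$. There are $C^1$ functions $\mathsf X_k(t)\in\R^d$ such that $|\mathsf X_k|\lesssim1$, $|\dot{\mathsf X}_k|\lesssim R^{-1}\max_j|\dot x_j|$, and
\[
\mathsf X_j-\mathsf X_k=\frac{x_j-x_k}R\qquad\text{whenever }|x_j-x_k|\le2R .
\]
\end{lemma}

\begin{proof}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Put $\vartheta_{jk}:=\vartheta(|x_j-x_k|/R)$. For a graph $\mathcal G$ on $\{1,\dots,N\}$, let
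\[
P_{\mathcal G}:=\prod_{\{j,k\}\in\mathcal G}\vartheta_{jk}\prod_{\{j,k\}\notin\mathcal G}(1-\vartheta_{jk}),
\]
and let $\bar x_k^{\mathcal G}$ be the barycenter of the connected component of $k$. Then $\sum_{\mathcal G}P_{\mathcal G}=1$. We set
\[
\mathsf X_k:=\sum_{\mathcal G}P_{\mathcal G}\frac{x_k-\bar x_k^{\mathcal G}}R .
\]
On the support of $P_{\mathcal G}$ we have $|x_k-\bar x_k^{\mathcal G}|\le3NR$. Since $|\dot R|\lesssim\max_j|\dot x_j|$, both bounds follow. If $|x_j-x_k|\le2R$, only graphs containing $\{j,k\}$ contribute, and for these $\bar x_j^{\mathcal G}=\bar x_k^{\mathcal G}$.
\end{proof}

\end{document}
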